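\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Ergodic Gibbs measures of convex\\ and submodular random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
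\maketitle

\begin{abstract}
This article concerns the ergodic gradient Gibbs measures of random functions from $\Z^d$ to $\Z$ or $\R$. The first main result is that, for every periodic convex nearest-neighbor potential, such a measure minimizes the specific free energy at its slope, provided that the free energy is finite and the slope allowable. This proves a conjecture of Sheffield, who established it for isotropic potentials and for discrete Lipschitz potentials. The second main result concerns integer-valued surfaces with finite-range submodular potentials, which may have many-body terms, unbounded gradients and hard constraints. We prove that two such measures of the same slope can be coupled so that the difference of the surfaces takes at most two consecutive values. It follows that the measure is unique if it is rough or if its slope is irrational, and that in all other cases it is determined by its average height. This extends Sheffield's classification beyond pair interactions, and answers the part of his question on submodular potentials that concerns uniqueness for integer-valued surfaces.
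\end{abstract}

\noindent 2020 \emph{Mathematics Subject Classification}. 82B20, 82B41, 60K35.

\smallskip
\noindent\emph{Keywords.} Gradient Gibbs measures, variational principle, specific free energy, submodular potentials, four functions theorem, height offset.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}

A random surface is a random function $\phi$ from $\Z^d$ to $E\in\{\Z,\R\}$ whose energy depends only on height differences. Its equilibrium states are the ergodic gradient Gibbs measures. Each has a slope, and the basic problem is to list the states of a given slope.

Funaki and Spohn~\cite{FS} proved uniqueness for real-valued surfaces with uniformly convex interactions. Sheffield~\cite{S} treated all \emph{simply attractive} potentials, which are the periodic convex nearest-neighbor ones. He showed that each allowable slope carries a state that is \emph{minimal}, meaning that no invariant measure of that slope has smaller specific free energy. He showed also that the minimal state is unique if $E=\R$, if $d=2$, if the slope is irrational, or if the state is rough. This theory left two gaps.

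The first gap is that non-minimal states were not excluded. For bounded spins they are excluded because any boundary condition can be joined to any configuration at a cost of boundary order. For surfaces this fails. A typical boundary condition may have rare and very deep pits, and it may be impossible to make the walls of a pit any steeper at an integrable cost. Sheffield proved that states of finite free energy are minimal for isotropic potentials and for discrete Lipschitz potentials, and conjectured the same in general~\cite[Conjecture~10.3.1]{S}. The recent work of Adhikari, Gheissari and Peled~\cite{AGP} on sloped surfaces and on families of non-crossing surfaces quotes the conjecture as open, and for this reason proves uniqueness among minimal states only.

The second gap is that Sheffield's uniqueness proof uses cluster swapping, which requires pair interactions. He asked whether his results extend to finite-range \emph{submodular} potentials, whose terms satisfy the FKG lattice condition. Lammers and Tassy~\cite{LT} answered this for strict convexity of the surface tension in the Lipschitz case, under a mild extra condition when $E=\Z$. Strict convexity gives the existence of an ergodic state at each slope, but it does not compare two states of the same slope. We know of no general uniqueness theorem for integer-valued surfaces with many-body interactions. The present article closes the first gap, and closes the second for $E=\Z$.

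\subsection{Description of the main results}

Write $\HH(\mu)$ for the specific free energy of an invariant gradient measure $\mu$, and $\sigma(u)$ for its infimum over the measures of slope $u$. A slope is \emph{allowable} if it lies in the interior of $\{\sigma<\infty\}$. By a \emph{phase} we mean an ergodic gradient Gibbs measure of finite specific free energy and allowable slope.

\begin{theorem*}[all phases are minimal]
For every simply attractive potential, with $E=\Z$ or $E=\R$, every phase $\mu$ of slope $u$ satisfies $\HH(\mu)=\sigma(u)$.
\end{theorem*}

This is Theorem~\ref{thm:minimal}. It assumes no symmetry and no upper bound on the growth of the potential. It removes the minimality hypothesis from the uniqueness theorems of~\cite{S} and~\cite{AGP}.

Say that two gradient measures \emph{interlace} if they can be coupled so that, for a suitable choice of additive constants, $\phi'\le\phi\le\phi'+1$ on all of $\Z^d$.

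\begin{theorem*}[interlacing and uniqueness]
Let $E=\Z$ and let the potential be submodular and of finite range. Any two phases of the same slope interlace. A slope carries at most one phase if it is irrational or if it carries a rough phase. At any other slope, a phase is determined by the law of its average height modulo one.
\end{theorem*}

The formal statements are Theorems~\ref{thm:interlace} and~\ref{thm:class}. Uniqueness can fail at rational slopes, already for pair interactions~\cite[Section~8.8]{S}. The theorem is a positive-temperature counterpart of the ordering of minimizers in the work of Moser~\cite{Mo} and Bangert~\cite{B}.

\subsection{Ideas and strategy of the proof}

Both proofs start from the construction of \emph{barriers}. Given a sample $h$ of a phase and a large box, we find functions $G^-\le h\le G^+$ which equal $h$ outside the box, have bounded mean energy per vertex, and are far from $h$ at most vertices inside. Any competing surface of the same slope can then be squeezed between the barriers at negligible cost, which gives minimality. Truncating a surface between two functions is a standard device~\cite{S,LT}. The new point is that suitable functions exist for an arbitrary convex potential.

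To construct $G^+$, we give each edge an energy budget, obtained by averaging the energy of $h$ along finitely many lines through that edge. We let $G^+$ be the largest function that respects all budgets. It is given by a shortest path problem, so we must show that every long path has a linear amount of slack. We delete from the path a random number of copies of a short pattern, and translate the remaining pieces to close the gaps. Averaging the increments of $h$ along the resulting paths produces the slack, and convexity keeps the averages within budget.

For the second theorem we couple two phases vertex by vertex, and replace the two surfaces by their average, rounded up and rounded down. This does not increase the energy. It does not decrease the entropy either, by an inequality of Gozlan, Roberto, Samson and Tetali~\cite{GRST}; see also~\cite{Sl}. The barriers show that no free energy can be gained in this way. Hence the four functions inequality~\cite{AD} is almost an equality for the two boundary conditions seen by a typical finite block. We then show that near-equality prevents the two surfaces from crossing inside the block.

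Displacement convexity of a specific free energy was used to prove uniqueness for the log-gas by Erbar, Huesmann and Lebl\'e~\cite{EHL}, where strictness comes from the energy. Here the energy need not be strictly convex, and strictness comes from the partition functions of blocks. Chan and Pak~\cite{CP} recently characterized exact equality in the four functions inequality. We need only a quantitative statement about two events, which we prove directly.

\subsection{Open questions}

We do not decide which slopes are rough. Sheffield conjectured that none is when $d\ge3$ and the potential is simply attractive; see~\cite{AGP} for progress. We also do not bound the number of phases at a rational slope. Finally, it would be interesting to know whether interlacing holds for specifications that are stochastically monotone but not submodular.

\section{The thermodynamical formalism}

\subsection{Gradient Gibbs measures}

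Fix $d\ge2$, a full-rank sublattice $\LL\subset\Z^d$, and $E\in\{\Z,\R\}$ with counting or Lebesgue measure. Distances on $\Z^d$ are in the supremum norm. Put $\Pi_n:=\{1,\dots,n\}^d$ and $\Sigma_n:=\{-n,\dots,n\}^d$. For a \emph{height function} $\phi:\Z^d\to E$, write $\phi_\Lambda$ for its restriction to $\Lambda$, and put $\theta_z\phi:=\phi(\cdot+z)$. For an ordered pair $e=(x,y)$, put $\nabla_e\phi:=\phi(y)-\phi(x)$.

A \emph{gradient measure} is a probability measure on the $\sigma$-algebra generated by the height differences. Its samples are defined up to an additive constant; unless stated otherwise we normalize them by $\phi(0)=0$. Invariance and ergodicity refer to shifts by $\LL$. An invariant measure $\mu$ with integrable differences has a \emph{slope}. This is the linear form $u$ such that $\mu(\phi(x+v)-\phi(x))=u(v)$ for all $x\in\Z^d$ and $v\in\LL$.

A \emph{potential} is an $\LL$-periodic family $\Phi=(\Phi_A)$ indexed by the finite subsets of $\Z^d$, where $\Phi_A(\phi)\in[0,\infty]$ depends only on the differences of $\phi$ in $A$. We require that $\Phi_A\equiv0$ if $|A|\le1$ or if the diameter of $A$ exceeds a constant $R$. A function has \emph{finite energy} if all terms are finite. For finite $\Lambda$, put
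\[
H_\Lambda:=\sum_{A\cap\Lambda\ne\emptyset}\Phi_A,\qquad Z_\Lambda(\psi):=\int e^{-H_\Lambda(\phi)}\,d\phi_\Lambda ,
\]
where $\phi=\psi$ outside $\Lambda$. Let $\gamma_\Lambda^\psi$ be the law of $\phi$ with density $e^{-H_\Lambda}/Z_\Lambda(\psi)$. A \emph{Gibbs measure} is a probability measure on height functions under which these kernels are almost surely well defined, and which they leave invariant. A \emph{gradient Gibbs measure} is a gradient measure with the same property. It is \emph{smooth} if it is the gradient law of a Gibbs measure, and \emph{rough} otherwise.

We use the extremal decomposition in the following form~\cite[Chapter~7]{G}, \cite[Chapter~3]{S}. Let $E=\Z$, let $\mu$ be a gradient Gibbs measure, and let $\Lambda_n\uparrow\Z^d$. For $\mu$-almost every $\psi$, the gradient law of $\gamma_{\Lambda_n}^\psi$ converges locally to an extremal gradient Gibbs measure $\mu^\psi$, which is $\mu$ conditioned on the tail. Moreover $\mu=\int\mu^\psi\,d\mu(\psi)$. The same holds for Gibbs measures.

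\subsection{Entropy and free energy}

For a random vector $X$ with coordinates in $E$, let $\Ent(X|\GG)$ be the expectation of minus the logarithm of its conditional density given $\GG$. Gibbs' inequality says that
\begin{equation}\label{eq:gibbs}
\Ent(X|\GG)\le-\EE\log Q(X)
\end{equation}
for every $\GG$-measurable density $Q$ of total mass at most one. For a single coordinate, the \emph{Laplace density}, proportional to $e^{-|t|}$, gives $\Ent(X|\GG)\le\EE|X|+1$.

Let $\mu$ be invariant with $\mu(\Phi_A)<\infty$ for all $A$. For the potentials of Section~\ref{sec:class} its differences are then integrable. Let $\Ent_n(\mu)$ be the entropy of the heights in $\Pi_n$ relative to one vertex of $\Pi_n$. By subadditivity, $n^{-d}\Ent_n(\mu)$ converges to some $s(\mu)\in[-\infty,\infty)$. The \emph{specific free energy} is
\[
\HH(\mu):=\lim_{n\to\infty}n^{-d}\mu(H_{\Pi_n})-s(\mu).
\]
If some $\mu(\Phi_A)$ is infinite, then $\HH(\mu):=\infty$. This is the functional of~\cite[Chapter~2]{S}. The surface tension $\sigma$, allowable slopes and phases are defined from it as in the introduction. For any random height function $g$, put
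\[
F_n(g):=\EE H_{\Pi_n}(g)-\Ent(g_{\Pi_n}|g_{\Z^d\smallsetminus\Pi_n}).
\]

\begin{lemma}\label{lem:basic}
Let $\phi$ be a sample from a phase $\mu$ of slope $u$. Then:
\begin{enumerate}
\item $\Ent(\phi_{\Pi_n}|\phi_{\Z^d\smallsetminus\Pi_n})=(s(\mu)+o(1))n^d$,
\item $F_n(\phi)=-\mu(\log Z_{\Pi_n})=(\HH(\mu)+o(1))n^d$,
\item $\EE|\phi(y)-\phi(x)-u(y-x)|=o(|y-x|)$ as $|y-x|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditional entropy is at most $\Ent_n(\mu)+O(1)$. For the converse, enlarge $\Pi_n$ by a frame of width $k\ge R$, where $k\Z^d\subset\LL$. By the Markov property, $\Ent_{n+2k}(\mu)$ is the conditional entropy plus the entropy of the differences in the frame. The frame is connected, so the latter is at most $O(n^{d-1})$. This proves the first statement, and the second follows from the Gibbs property.

For $v\in\LL$, the ergodic theorem shows that $(\phi(rv)-\phi(0))/r$ converges in $L^1$. The limit is invariant under all of $\LL$ because differences are integrable, and so it equals $u(v)$. The third statement follows on writing $y-x$ in a basis of $\LL$, up to a bounded remainder.
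\end{proof}

\section{The class of models}\label{sec:class}

\subsection{Simply attractive and submodular potentials}

We always assume that for nearest neighbors $x$ and $y$,
\[
\Phi_{\{x,y\}}(\phi)=V_{xy}(\phi(y)-\phi(x)),
\]
where $V_{xy}:E\to[0,\infty]$ is convex and tends to infinity in both directions. Thus $V_{xy}(t)\ge c|t|-C$ for some $c>0$. In particular $\int e^{-H_\Lambda/2}d\phi_\Lambda$ is bounded uniformly in the boundary condition, for each $\Lambda$. If $E=\R$ we take $V_{xy}$ lower semicontinuous, which changes it on a null set only.

\begin{definition}
The potential $\Phi$ is \emph{simply attractive} if all its other terms vanish. It is \emph{submodular} if
\[
\Phi_A(\phi\vee\psi)+\Phi_A(\phi\wedge\psi)\le\Phi_A(\phi)+\Phi_A(\psi)\qquad\text{for all }A,\phi,\psi.
\]
\end{definition}

Simply attractive potentials are submodular. From now on, either $E=\R$ and $\Phi$ is simply attractive, or $E=\Z$ and $\Phi$ is submodular. Since $\Phi_A\ge0$, in both cases
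\begin{equation}\label{eq:lattice}
\max\{\Phi_A(\phi\vee\psi),\Phi_A(\phi\wedge\psi)\}\le\Phi_A(\phi)+\Phi_A(\psi).
\end{equation}

\subsection{Convexity}

For $E=\Z$, define the \emph{midpoints} $m^+(\phi,\psi):=\lceil(\phi+\psi)/2\rceil$ and $m^-(\phi,\psi):=\lfloor(\phi+\psi)/2\rfloor$. Adding an integer to $\psi$ changes this pair only by additive constants and possibly an interchange. The next lemma is known from discrete convex analysis~\cite{Mu}. We recall the argument given for surfaces in~\cite[Section~13.2]{LT}.

\begin{lemma}[midpoint convexity]\label{lem:mid}
If $E=\Z$, then
\[
\Phi_A(m^+(\phi,\psi))+\Phi_A(m^-(\phi,\psi))\le\Phi_A(\phi)+\Phi_A(\psi).
\]
\end{lemma}

\begin{proof}
Replacing $(\phi,\psi)$ by $(\phi\vee(\psi+k),\phi\wedge(\psi+k))$ preserves the left side and does not increase the right side. It turns the difference $f=\phi-\psi$ into $|f-k|$. If $\min_Af<k<\max_Af$, this reduces the oscillation $\osc_Af:=\max_Af-\min_Af$. After finitely many steps $\osc_Af\le1$, and then the two sides are equal.
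\end{proof}

A \emph{bond} is an ordered pair $e=(x,y)$ of distinct vertices lying in some $A$ with $\Phi_A\not\equiv0$. Write $\bar e:=(y,x)$, and define
\[
W_e(t):=\inf\Big\{\sum_{A\ni x,y}\Phi_A(\phi):\nabla_e\phi=t\Big\}.
\]
If $E=\Z$, extend $W_e$ to $\R$ by linear interpolation. Note that $W_{\bar e}(t)=W_e(-t)$.

\begin{lemma}[reduction to bonds]\label{lem:bonds}
Each $W_e$ is convex and lower semicontinuous. For every height function $\phi$,
\[
\Phi_A(\phi)\le\sum_{\text{bonds $e$ in $A$}}W_e(\nabla_e\phi).
\]
\end{lemma}

\begin{proof}
For $E=\R$ we have $W_e=V_e$ and there is nothing to prove. For $E=\Z$, convexity follows from Lemma~\ref{lem:mid}, applied to functions that vanish at $x$. Let $\Phi_A\not\equiv0$. For distinct $x,y\in A$, choose $\phi_{xy}$ which agrees with $\phi$ at $x$ and $y$ and nearly attains the infimum defining $W_{(x,y)}$. Then $\max_y\phi_{xy}\ge\phi$ on $A$, with equality at $x$. Hence $\phi=\min_x\max_y\phi_{xy}$ on $A$. Now apply~\eqref{eq:lattice}.
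\end{proof}

\section{Main results}

\subsection{The variational principle}

\begin{theorem}[all phases are minimal]\label{thm:minimal}
Let $E\in\{\Z,\R\}$ and let $\Phi$ be simply attractive. If $\mu$ is an ergodic gradient Gibbs measure with $\HH(\mu)<\infty$ and with allowable slope $u$, then $\HH(\mu)=\sigma(u)$.
\end{theorem}

\begin{remark*}
The slope must be allowable. Take $d=2$, $E=\Z$, and $V(t)=t^2$ for $|t|\le1$, with $V=\infty$ otherwise. If $S$ is a two-sided simple random walk, then $\phi(x)=x_1+S(x_2)$ admits no finite modification of finite energy. Its law is therefore an ergodic gradient Gibbs measure. It has slope $(1,0)$ and free energy $2$, whereas $\phi(x)=x_1$ has free energy $1$.
\end{remark*}

\subsection{Interlacing and classification}

\begin{theorem}[interlacing]\label{thm:interlace}
Let $E=\Z$, let $\Phi$ be submodular, and let $\mu$ and $\mu'$ be phases of the same slope, possibly equal. Then $\mu^\psi$ and $\mu'^{\psi'}$ interlace for $\mu\times\mu'$-almost every $(\psi,\psi')$. In particular $\mu$ and $\mu'$ interlace.
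\end{theorem}

For a height function $\psi$, with any additive constant, define
\[
\kappa^\psi:=\lim_{n\to\infty}\gamma_{\Sigma_n}^\psi,\qquad
M^\psi(x):=\kappa^\psi(\phi(x)),\qquad
\chi(\psi):=\lim_{n\to\infty}n^{-d}\sum_{x\in\Pi_n}\big(M^\psi(x)-u(x)\big),
\]
whenever these exist. The first limit is local and is required to be a probability measure. Following~\cite{S}, we call $\chi$ the \emph{height offset}. A slope $u$ is \emph{rational}, with denominator $q$, if $u(\LL)+\Z=q^{-1}\Z$. Write $\preceq$ for stochastic domination.

\begin{theorem}[classification of phases]\label{thm:class}
Let $E=\Z$, let $\Phi$ be submodular, and let $u$ be a slope that carries a phase. Then exactly one of the following holds.
\begin{enumerate}
\item There is only one phase of slope $u$, and it is rough and extremal.
\item All phases of slope $u$ are smooth, and $\kappa^\psi$ and $\chi(\psi)$ exist almost surely under each of them. For independent samples $\psi,\psi'$ from any two of them, almost surely $\chi(\psi)\le\chi(\psi')$ implies $\kappa^\psi\preceq\kappa^{\psi'}$, whatever the additive constants. Moreover:
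\begin{enumerate}
\item If $u$ is irrational, then there is only one phase, and $\chi$ is uniform modulo one.
\item If $u$ has denominator $q$, then in each phase $\chi$ modulo one is uniform on a coset of $q^{-1}\Z/\Z$. The coset determines the phase, which has exactly $q$ extremal components.
\end{enumerate}
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:minimal} is proved in Section~\ref{sec:minimal}, Theorem~\ref{thm:interlace} in Section~\ref{sec:interlace}, and Theorem~\ref{thm:class} in Section~\ref{sec:classification}.

\section{Barriers}

This section contains the construction on which all three theorems rest. The barriers are real-valued, also when $E=\Z$.

\begin{theorem}[barriers]\label{thm:barrier}
Let $h$ be a sample from a phase. There are constants $\delta>0$ and $C<\infty$ with the following property. For every integer $N\ge1$ and every finite $\Lambda$, there are functions $G^\pm:\Z^d\to\R$, depending measurably on $h$, such that:
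\begin{enumerate}
\item $G^-\le h\le G^+$, with equality outside $\Lambda$,
\item the variables $W_e(\nabla_eG^\pm)$ are uniformly integrable over $e$, $N$ and $\Lambda$,
\item $\PP(|G^\pm(x)-h(x)|\ge\delta N)\to1$ as $N\to\infty$, uniformly over $\Lambda$ and over the vertices $x$ at distance at least $CN$ from $\Z^d\smallsetminus\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct $G=G^+$. For $G^-$, change the sign of all heights. Let $u$ be the slope of the phase and let $\iota$ be the index of $\LL$ in $\Z^d$.

\emph{Patterns.} A \emph{pattern} is a path of at most $\iota$ bonds whose displacement is a nonzero vector of $\LL$. Up to shifts by $\LL$ there are finitely many types of pattern. Number them $1,\dots,J$, and let $v_j$ be the displacement of type $j$. Since $u$ is allowable, there is an invariant measure $\nu_j$ of finite specific free energy whose slope $u_j$ satisfies $u_j(v_j)>u(v_j)$. Put $s_e^j:=\nu_j(\nabla_e\phi)$. By Jensen's inequality and periodicity, there are $C_0<\infty$ and $\delta>0$ such that
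\begin{equation}\label{eq:pattern}
W_e(s^j_e)\le C_0,\qquad \sum_{e\in p}s_e^j=u_j(v_j)\ge u(v_j)+4\delta
\end{equation}
for all $e$ and $j$ and every pattern $p$ of type $j$.

\emph{Definition of the barrier.} Give each bond the budget
\[
b_e:=C_0+W_e(\nabla_eh)+\frac2N\sum_{j=1}^J\sum_{i=1}^NW_e(\nabla_{e-iv_j}h).
\]
We have $b_{\bar e}=b_e$ and $W_e=W_{e-iv_j}$. The variables $W_e(\nabla_eh)$ are integrable and have finitely many distinct laws. Hence the budgets are uniformly integrable over $e$ and $N$. Put $\ell_e:=\sup\{t:W_e(t)\le b_e\}$. Then $\ell_e\ge\nabla_eh$, and $\ell_e<\infty$ for nearest neighbors. Define
\[
G(x):=\inf\Big\{h(y)+\sum_{e\in p}\ell_e:\ y\notin\Lambda,\ p\text{ a path of bonds from $y$ to $x$}\Big\}.
\]
Since $\ell_e\ge\nabla_eh$, the first property holds, and the infimum may be restricted to self-avoiding paths. Moreover $-\ell_{\bar e}\le\nabla_eG\le\ell_e$. Thus $W_e(\nabla_eG)\le b_e$, which is the second property.

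\emph{Shortening a path.} Put $C:=2\iota JR$, and let $x$ be at distance at least $CN$ from $\Z^d\smallsetminus\Lambda$. Fix $h$ and a self-avoiding path $p$ from some $y\notin\Lambda$ to $x$. Any $\iota$ consecutive bonds of $p$ visit two distinct vertices that are congruent modulo $\LL$, and so contain a pattern. As $p$ has at least $2N\iota J$ bonds, it contains $2N$ bond-disjoint patterns of one type $j$. Number them in the order of the path, and write $v=v_j$.

Let $a$ and $r$ be independent and uniform in $\{1,\dots,N\}$, and write $\mathbf E$ for the average over them. Delete the patterns numbered $a+1,\dots,a+r$. For a bond $e$ of $p$ that is not deleted, let $i(e)$ be the number of deleted patterns before it. The shifted bonds $e-i(e)v$ form a path from $y$ to $x-rv$. Put
\[
t_e:=\begin{cases}s_e^j&\text{if $e$ is deleted},\\ \nabla_{e-i(e)v}h&\text{otherwise.}\end{cases}
\]
By~\eqref{eq:pattern},
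\begin{equation}\label{eq:short}
\sum_{e\in p}t_e\ge h(x-rv)-h(y)+r(u(v)+4\delta).
\end{equation}
Suppose that exactly $k$ of the $2N$ patterns are completed before $e$. If $e$ is not deleted, then $i(e)=\min\{(k-a)^+,r\}$. A given value $i\ge1$ requires $a=k-i$ or $r=i$, and so has probability at most $2/N$. Convexity now gives
\[
W_e(\mathbf Et_e)\le\mathbf EW_e(t_e)\le b_e,
\]
whence $\mathbf Et_e\le\ell_e$. Average~\eqref{eq:short} and take the infimum over $p$. Since $\mathbf Er\ge N/2$, we obtain
\[
G(x)-h(x)\ge2\delta N-\sum_{j=1}^J\frac1N\sum_{r=1}^N\big|h(x-rv_j)-h(x)+ru(v_j)\big|.
\]
By Lemma~\ref{lem:basic}, the last term has expectation $o(N)$, uniformly in $x$. This proves the third property.
\end{proof}

\section{Proof of minimality}\label{sec:minimal}

\begin{proposition}[comparison]\label{prop:compare}
Let $\mu$ be a phase of slope $u$. Let $(g_n)$ be random height functions such that the variables $\Phi_A(g_n)$ are uniformly integrable over $A$ and $n$, and such that
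\[
\sum_{x\in\Pi_n}\EE|g_n(x)-u(x)|=o(n^{d+1}).
\]
Then $F_n(g_n)\ge(\HH(\mu)-o(1))n^d$.
\end{proposition}

\begin{proof}
Write $g=g_n$, $H=H_{\Pi_n}$ and $Z=Z_{\Pi_n}$. We may assume that $F_n(g)<\infty$. We use repeatedly that a sum of uniformly integrable variables, over a random set of expected size $o(n^d)$ among $O(n^d)$ indices, has expectation $o(n^d)$.

Let $h$ be a sample from $\mu$, independent of $g$. By Lemma~\ref{lem:basic} we can choose $N=N(n)\to\infty$ with $N=o(n)$ such that
\begin{equation}\label{eq:close}
\sum_{x\in\Pi_n}\EE\big(|g(x)-u(x)|+|h(x)-u(x)|\big)=o(Nn^d).
\end{equation}
Let $G^\pm$ be the barriers for $h$, with this $N$ and with $\Lambda=\Pi_n$.

\emph{The discrete case.} Let $t$ be independent and uniform in $[0,1)$, and put $Y^\pm:=\lfloor G^\pm+t\rfloor$. Define
\begin{equation}\label{eq:xi}
\xi:=(g\vee Y^-)\wedge Y^+ .
\end{equation}
Let $T$ be the set of $x\in\Pi_n$ at which $G^-(x)+1\le g(x)\le G^+(x)-1$ fails. Then $\xi=h$ outside $\Pi_n$ and $\xi=g$ on $\Pi_n\smallsetminus T$. Theorem~\ref{thm:barrier} and~\eqref{eq:close} give $\EE|T|=o(n^d)$.

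If $A\subset\Pi_n\smallsetminus T$, then $\Phi_A(\xi)=\Phi_A(g)$. There are $O(|T|+n^{d-1})$ other terms in $H$. For these, \eqref{eq:lattice} gives $\Phi_A(\xi)\le\Phi_A(g)+\Phi_A(Y^-)+\Phi_A(Y^+)$. The set $T$ does not depend on $t$, and the average of $W_e(\nabla_eY^\pm)$ over $t$ is $W_e(\nabla_eG^\pm)$. Lemma~\ref{lem:bonds} and Theorem~\ref{thm:barrier} therefore yield
\begin{equation}\label{eq:energy}
\EE H(\xi)\le\EE H(g)+o(n^d).
\end{equation}

Let $\GG$ be generated by $h$, $t$ and the values of $g$ outside $\Pi_n$. Given $\GG$, the map $g_{\Pi_n}\mapsto(T,\xi,g_T)$ is injective. Let $\pi$ be the law of $T$. Its entropy is $o(n^d)$ because $\EE|T|=o(n^d)$. Let $Q_1$ be the product over $x\in T$ of the Laplace density at $g(x)-g(x-\mathbf e_1)$, where $\mathbf e_1$ is the first basis vector. This is a probability density for $g_T$ given the other values of $g$, and $-\EE\log Q_1=o(n^d)$. Hence
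\[
Q:=\pi(T)\,\frac{e^{-H(\xi)}}{Z(h)}\,Q_1
\]
has mass at most one as a function of $g_{\Pi_n}$. By~\eqref{eq:gibbs} and~\eqref{eq:energy},
\[
\Ent(g_{\Pi_n}|\GG)\le\EE H(g)+\EE\log Z(h)+o(n^d).
\]
The left side is the entropy that appears in $F_n(g)$. Lemma~\ref{lem:basic} completes the proof.

\emph{The continuous case.} Truncation at $G^\pm$ would produce a singular law, so we add noise to the barriers. Given $h$ and $g$, let $w$ have law $\gamma_{\Pi_n}^h$. Then $w$ is again a sample from $\mu$. Put $Y^\pm:=(w+G^\pm)/2$ and define $\xi$ by~\eqref{eq:xi}. Let $\tau\in\{-,0,+\}^{\Pi_n}$ record whether $g$ is below $Y^-$, between $Y^-$ and $Y^+$, or above $Y^+$, and put $T:=\{\tau\ne0\}$. As before $\EE|T|=o(n^d)$, and the law $\pi$ of $\tau$ has entropy $o(n^d)$. Convexity gives $2\Phi_A(Y^\pm)\le\Phi_A(w)+\Phi_A(G^\pm)$, so~\eqref{eq:energy} holds again.

Let $\GG$ be generated by $h$ and the values of $g$ outside $\Pi_n$. Let $\zeta$ equal $g$ on $T$ and $w$ on $\Pi_n\smallsetminus T$. For fixed $\tau$ and given $\GG$, the map $(g_{\Pi_n},w_{\Pi_n})\mapsto(\xi_{\Pi_n},\zeta)$ is the restriction of an affine bijection with Jacobian $2^{-|T|}$. The pair $(\tau,\xi)$ determines $g$ outside $T$ and $w$ on $T$.

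We next choose a density for $\zeta$ given these data. For $g_T$ take $Q_1$ as above. For the values of $w$, fix $k$ with $k\Z^d\subset\LL$, and let $p_k$ be the density under $\mu$ of the differences in $\Pi_k$. The function $\log p_k$ is integrable because $s(\mu)$ is finite. Partition $\Pi_n\smallsetminus T$ into pieces: the boxes $\Pi_k+z$ with $z\in k\Z^d$ that it contains, and single vertices. Let $Q_2$ be the product of the following factors:
\begin{enumerate}
\item for each box, $p_k$ evaluated at the differences of $w$ in that box,
\item for each piece, the Laplace density at $w(x)-w(x-\mathbf e_1)$, where $x$ is its least vertex.
\end{enumerate}
Ordering the pieces by the first coordinate of their least vertex shows that $Q_2$ is a probability density for $w$ on $\Pi_n\smallsetminus T$, given its other values. In expectation, there are $o(n^d)$ single vertices, and $o(n^d)$ boxes $\Pi_k+z$ meet $T$. Therefore
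\[
-\EE\log Q_2\le(n/k)^d(\Ent_k(\mu)+C_1)+o(n^d),
\]
with $C_1$ independent of $k$.

By the change of variables, $Q:=\pi(\tau)2^{-|T|}Z(h)^{-1}e^{-H(\xi)}Q_1Q_2$ has mass at most one as a function of $(g_{\Pi_n},w_{\Pi_n})$. These two vectors are independent given $\GG$. Thus~\eqref{eq:gibbs}, \eqref{eq:energy} and Lemma~\ref{lem:basic} give
\[
\Ent(g_{\Pi_n}|\GG)+s(\mu)n^d\le\EE H(g)-\HH(\mu)n^d+(n/k)^d(\Ent_k(\mu)+C_1)+o(n^d).
\]
Divide by $n^d$, and let first $n$ and then $k$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Sheffield proved that for every simply attractive potential and every allowable slope $u$, there is an ergodic gradient Gibbs measure $\mu_u$ of slope $u$ with $\HH(\mu_u)=\sigma(u)$~\cite[Chapter~8]{S}. Let each $g_n$ be a sample from $\mu_u$. By Lemma~\ref{lem:basic}, Proposition~\ref{prop:compare} applies and gives $\sigma(u)\ge\HH(\mu)$. The reverse inequality holds by the definition of $\sigma$.
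\end{proof}

\section{The defect}

In Sections~\ref{sec:ad} to~\ref{sec:classification}, $E=\Z$ and $\Phi$ is submodular. All boundary conditions have finite energy.

\subsection{Correlation inequalities}\label{sec:ad}

We use the following theorem. Let $f_1,\dots,f_4:\Z^n\to[0,\infty)$ satisfy
\[
f_1(a)f_2(b)\le f_3(a\vee b)f_4(a\wedge b)\qquad\text{for all }a,b.
\]
Then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. This is due to Ahlswede and Daykin~\cite{AD}. The same conclusion holds with $m^+(a,b)$ and $m^-(a,b)$ in place of $a\vee b$ and $a\wedge b$; see Klartag and Lehec~\cite{KL} for $n=1$ and Halikias, Klartag and Slomka~\cite{HKS} in general.

\begin{definition}[defect]
For a finite set $B$ and boundary conditions $\eta,\eta'$, put
\[
D_B(\eta,\eta'):=\log\frac{Z_B(m^+(\eta,\eta'))\,Z_B(m^-(\eta,\eta'))}{Z_B(\eta)\,Z_B(\eta')}.
\]
\end{definition}

The defect is unchanged when an integer is added to $\eta'$. It is nonnegative by Lemma~\ref{lem:mid} and the midpoint form of the theorem. The pair $(\eta\vee\eta',\eta\wedge\eta')$ has the same midpoints as $(\eta,\eta')$, and its defect is nonnegative too. Hence
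\[
Z_B(\eta\vee\eta')Z_B(\eta\wedge\eta')\le e^{D_B(\eta,\eta')}Z_B(\eta)Z_B(\eta').
\]
For events $X$ and $X'$, let $X\vee X'$ and $X\wedge X'$ be the sets of pairwise maxima and minima. The Ahlswede--Daykin theorem gives
\begin{equation}\label{eq:ad}
\gamma_B^\eta(X)\,\gamma_B^{\eta'}(X')\le e^{D_B(\eta,\eta')}\,\gamma_B^{\eta\vee\eta'}(X\vee X')\,\gamma_B^{\eta\wedge\eta'}(X\wedge X').
\end{equation}
If $\eta\ge\eta'$, then the partition functions cancel, and
\begin{equation}\label{eq:holley}
\gamma_B^\eta(X)\,\gamma_B^{\eta'}(X')\le\gamma_B^{\eta}(X\vee X')\,\gamma_B^{\eta'}(X\wedge X').
\end{equation}

Let $X$ be closed under $\vee$ and $\wedge$. Then~\eqref{eq:holley} contains the Holley and FKG inequalities for the measures conditioned on $X$, whenever these are defined. That is, $\gamma_B^{\eta'}(\cdot|X)\preceq\gamma_B^\eta(\cdot|X)$, and increasing events are nonnegatively correlated under each. This applies to a \emph{threshold event} $[x,i]:=\{\phi:\phi(x)\ge i\}$ and to its complement.

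\subsection{The sequential coupling}

Enumerate a finite set $B$ and attach to its vertices independent uniform variables in $(0,1)$. Sample from $\gamma_B^\eta$ one vertex at a time, by evaluating the conditional quantile function at the uniform variable. Using the same variables for all $\eta$ defines the \emph{sequential coupling}. The sample commutes with the addition of integers to $\eta$. It is increasing in $\eta$, by the Holley inequality and induction.

The next lemma is due to Gozlan, Roberto, Samson and Tetali~\cite{GRST} for laws of finite support. We give a short proof that covers all laws.

\begin{lemma}\label{lem:entropy}
Let $X,Y:(0,1)\to\Z$ be nondecreasing, and regard them as random variables. Then $\Ent(m^+(X,Y))+\Ent(m^-(X,Y))\ge\Ent(X)+\Ent(Y)$.
\end{lemma}

\begin{proof}
Let $p_j:=\PP(X=j)$. For $c\in(0,1)$, let $L_X(c)$ be the measure of the set of $t\in(0,1-c)$ with $X(t)=X(t+c)$. Then $1-L_X(c)=\sum_j\min(p_j,c)$, and so
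\[
1+\Ent(X)=\int_0^1\frac{1-L_X(c)}c\,dc.
\]
Suppose that $X+Y$ increases by $k$ between $t$ and $t+c$. Then at least $(2-k)^+$ of the two functions $X,Y$ are unchanged, and exactly $(2-k)^+$ of the two midpoints are unchanged. Therefore $L_{m^+}+L_{m^-}\le L_X+L_Y$.
\end{proof}

\subsection{The defect controls crossings}

\begin{lemma}[crossing lemma]\label{lem:cross}
Let $\phi\sim\gamma_B^\eta$ and $\phi'\sim\gamma_B^{\eta'}$ be sequentially coupled. For threshold events $X$ and $Y$, let $p$ be the probability that $\phi\in X\smallsetminus Y$ and $\phi'\in Y\smallsetminus X$. Then
\[
p^2\,\Cov_{\gamma_B^\eta}(X,Y)\le D_B(\eta,\eta').
\]
\end{lemma}

\begin{proof}
We may assume that the covariance is positive. Write $D$ for the defect. Write $\alpha,\alpha',\beta,\beta'$ for the measures with boundary conditions $\eta,\eta',\eta\vee\eta',\eta\wedge\eta'$, and $a,a',b,b'$ for the probabilities that they give to $X$.

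Apply~\eqref{eq:ad} with both events equal to $X$, and then with both equal to $X^c$. Since $1-e^{-D}\le D$, we get
\[
bb'-aa'\ge-D,\qquad(1-b)(1-b')-(1-a)(1-a')\ge-D.
\]
These are the values at $t=0$ and $t=1$ of the affine function $(t-b)(t-b')-(t-a)(t-a')$. Its value at $t=b$ is therefore at least $-D$, that is,
\begin{equation}\label{eq:product}
(b-a)(b-a')\le D.
\end{equation}

The sample from $\beta$ in the sequential coupling lies above both $\phi$ and $\phi'$. Hence $b-a'\ge p$ and $\beta(Y)-\alpha(Y)\ge p$. The Holley inequality, conditionally on $Y$ and on $Y^c$, gives
\begin{align*}
b&\ge\beta(Y)\alpha(X|Y)+\beta(Y^c)\alpha(X|Y^c)\\
&=a+\big(\beta(Y)-\alpha(Y)\big)\big(\alpha(X|Y)-\alpha(X|Y^c)\big)\ge a+p\Cov_\alpha(X,Y).
\end{align*}
Insert the two lower bounds into~\eqref{eq:product}.
\end{proof}

\begin{lemma}[strict positivity]\label{lem:strict}
Let $\mu$ be a phase and let $x,y\in\Z^d$. For $\mu$-almost every $\eta$ and all sufficiently large $n$, the events $[x,\eta(x)]$ and $[y,\eta(y)+1]$ have positive covariance under $\gamma_{\Sigma_n}^\eta$.
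\end{lemma}

\begin{proof}
Fix a vertex $z$ and an integer $k\ge0$. Apply Theorem~\ref{thm:barrier} with $N\to\infty$, round the barrier down, and use Lemma~\ref{lem:bonds}. This shows that almost surely there is a function $G\ge\eta$ of finite energy, equal to $\eta$ outside a finite set, with $G(z)\ge\eta(z)+k$. The function $G\wedge(\eta+k)$ has the same properties, with equality at $z$. The same holds downwards. Thus the support of $\phi(z)$ under $\gamma_{\Sigma_n}^\eta$ increases to $\Z$.

Let $z$ and $z'$ be nearest neighbors, and put $V=V_{zz'}$. The law of $(\phi(z),\phi(z'))$ has the form $e^{-V(b-a)}w(a,b)$. Both factors are log-supermodular, the second by the Ahlswede--Daykin theorem. Suppose that the two heights are independent. Then on the product of their supports both factors are positive and satisfy the lattice inequality with equality. For large $n$, this makes $V$ finite and affine on any prescribed interval, which is impossible since $V\to\infty$ in both directions. So for large $n$ the two heights are dependent. Some threshold events at $z$ and $z'$ then have nonzero covariance, which is positive by FKG.

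Two threshold events at the same vertex are nested. They have positive covariance as soon as both have probability in $(0,1)$. Finally, for threshold events $X,X',X''$, conditioning on the indicator of $X'$ and applying FKG gives
\[
\Cov(X,X'')\Var(1_{X'})\ge\Cov(X,X')\Cov(X',X'').
\]
Positive covariance is thus a transitive relation. The lemma follows by applying this along a lattice path from $x$ to $y$.
\end{proof}

\section{Proof of interlacing}\label{sec:interlace}

Fix phases $\mu$ and $\mu'$ of the same slope $u$, with independent samples $\psi$ and $\psi'$.

\begin{proposition}[small defect]\label{prop:defect}
Let $B$ be finite, $r\ge1$ and $\varepsilon>0$. There are a finite set $\Lambda\supset B\cup\Sigma_r$ and, given $(\psi,\psi')$, a coupling $(\eta,\eta')$ of $\gamma_\Lambda^\psi$ and $\gamma_\Lambda^{\psi'}$, such that $\EE D_B(\eta,\eta')\le\varepsilon$.
\end{proposition}

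\begin{proof}
Fix $k$ so large that the translates $B+z$, $z\in k\LL$, are at mutual distance greater than $R$. Call those contained in $\Pi_n$ \emph{blocks}. Let $\Delta$ be their union, and put $S:=\Pi_n\smallsetminus\Delta$. Let $(\eta,\eta')$ be the sequential coupling of $\gamma_{\Pi_n}^\psi$ and $\gamma_{\Pi_n}^{\psi'}$, for an enumeration that starts with $S$. Then $\eta$ and $\eta'$ are samples from $\mu$ and $\mu'$. Put $m^\pm:=m^\pm(\eta,\eta')$, and obtain $g^\pm$ from $m^\pm$ by resampling in $\Delta$ with $\gamma_\Delta$.

We check that Proposition~\ref{prop:compare} applies to $g^\pm$. The variables $\Phi_A(m^\pm)$ are uniformly integrable by Lemma~\ref{lem:mid}. For a block $B'$ we have $Z_{B'}(m)\ge e^{-H_{B'}(m)}$, and so
\[
\gamma_{B'}^m\big(H_{B'}>2H_{B'}(m)+t\big)\le e^{-t/2}\sum_{\phi_{B'}}e^{-H_{B'}(\phi)/2}\le C_Be^{-t/2}.
\]
Hence the variables $\Phi_A(g^\pm)$ are uniformly integrable too. It follows that $\EE|g^\pm(x)-m^\pm(x)|$ is bounded, and Lemma~\ref{lem:basic} gives the second hypothesis. Compare $g^+$ with $\mu$ and $g^-$ with $\mu'$. This yields
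\begin{equation}\label{eq:nogain}
F_n(\eta)+F_n(\eta')-F_n(g^+)-F_n(g^-)\le o(n^d).
\end{equation}

Let $H'$ be the sum of the terms of $H_{\Pi_n}$ that do not meet $\Delta$. Summing out the heights in $\Delta$ gives
\begin{align*}
F_n(\eta)&=\EE\big[H'(\eta)-\log Z_\Delta(\eta)\big]-\Ent(\eta_S|\psi,\psi'),\\
F_n(g^\pm)&\le\EE\big[H'(m^\pm)-\log Z_\Delta(m^\pm)\big]-\Ent(m^\pm_S|\psi,\psi'),
\end{align*}
and the first line holds also for $\eta'$. The second line is an inequality because further conditioning reduces entropy. All terms are finite.

By Lemma~\ref{lem:mid}, $H'(m^+)+H'(m^-)\le H'(\eta)+H'(\eta')$. For $x\in S$, let $\GG_x$ be generated by $\psi$, $\psi'$ and the values of $\eta$ and $\eta'$ at the vertices before $x$. The chain rule and Lemma~\ref{lem:entropy} give
\begin{align*}
\sum_\pm\Ent(m^\pm_S|\psi,\psi')&\ge\sum_{x\in S}\sum_\pm\Ent(m^\pm(x)|\GG_x)\\
&\ge\sum_{x\in S}\big(\Ent(\eta(x)|\GG_x)+\Ent(\eta'(x)|\GG_x)\big)\\
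&=\Ent(\eta_S|\psi,\psi')+\Ent(\eta'_S|\psi,\psi').
\end{align*}
The last step uses that the conditional law of each surface depends only on its own past. The left side of~\eqref{eq:nogain} is therefore at least $\EE D_\Delta(\eta,\eta')$.

The partition function $Z_\Delta$ factorizes over the blocks, so $D_\Delta$ is the sum of their defects, which are nonnegative. The number of blocks $B+z$ with $\Sigma_r+z\subset\Pi_n$ is of order $n^d$. For large $n$, one of them has expected defect at most $\varepsilon$. Shift by $z$, which preserves $\mu\times\mu'$, and take $\Lambda:=\Pi_n-z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interlace}]
Fix a finite set $K$. For gradient laws $\alpha$ and $\alpha'$, let $c_K(\alpha,\alpha')$ be the infimum over couplings of the probability that $\osc_K(\phi-\phi')\ge2$. In each argument, $c_K$ is $1$-Lipschitz for the total variation distance between the laws of the differences in $K$.

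Fix $\delta>0$. By Lemma~\ref{lem:strict} there are a box $B\supset K$ and $c>0$ such that, with $\mu$-probability at least $1-\delta$,
\begin{equation}\label{eq:good}
\Cov_{\gamma_B^\phi}\big([x,\phi(x)],[y,\phi(y)+1]\big)\ge c\qquad\text{for all }x,y\in K.
\end{equation}
Fix a vertex $o\notin B$. Choose an integer $L$ such that $\max_K|\phi-\phi(o)|\le L$ with probability at least $1-\delta$, under both $\mu$ and $\mu'$.

Take $\Lambda$ and $(\eta,\eta')$ from Proposition~\ref{prop:defect}. Given these, let $(\phi,\phi')$ be the sequential coupling of $\gamma_B^\eta$ and $\gamma_B^{\eta'}$, with fresh uniform variables. Given $(\psi,\psi')$, this is again a coupling of $\gamma_\Lambda^\psi$ and $\gamma_\Lambda^{\psi'}$.

Suppose that $\osc_K(\phi-\phi')\ge2$. Then there are $x,y\in K$ and $k\in\Z$ with $\phi(x)>\phi'(x)+k$ and $\phi(y)<\phi'(y)+k$. Put $i:=\phi(x)$ and $j:=\phi(y)+1$. Then
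\[
\phi\in[x,i]\smallsetminus[y,j],\qquad\phi'+k\in[y,j]\smallsetminus[x,i].
\]
Outside an event of probability $3\delta$, the bound~\eqref{eq:good} holds and $(x,y,i,j,k)$ lies in a set of size at most $|K|^2(4L+1)^3$ determined by $(\eta,\eta')$. Apply Lemma~\ref{lem:cross} to $(\eta,\eta'+k)$, for each tuple in this set whose covariance is at least $c$. With Jensen's inequality we obtain
\[
\EE\,c_K(\gamma_\Lambda^\psi,\gamma_\Lambda^{\psi'})\le3\delta+|K|^2(4L+1)^3\sqrt{\varepsilon/c}.
\]

Consider the expected total variation distance between $\gamma_\Lambda^\psi$ and $\mu^\psi$ on the differences in $K$. By the reverse martingale property it is at most the same quantity for $\Sigma_r$, which tends to zero as $r\to\infty$. The same holds for $\mu'$. Let $r\to\infty$ and $\varepsilon\to0$, and then $\delta\to0$. We conclude that $c_K(\mu^\psi,\mu'^{\psi'})=0$ almost surely, for every finite $K$. By convexity also $c_K(\mu,\mu')=0$.

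The couplings of two fixed gradient measures form a tight family. Passing to a limit as $K\uparrow\Z^d$ gives a coupling in which $\phi-\phi'$ has oscillation at most one on $\Z^d$.
\end{proof}

\section{Classification of the phases}\label{sec:classification}

\subsection{Rough and smooth extremal measures}

Write $\|\alpha-\alpha'\|_K$ for the total variation distance between the laws of $\phi_K$. As in~\cite[Chapter~8]{S}, the distinction between rough and smooth comes from log-concavity.

Fix $a\in\Z^K$ and put $p_a(j):=\gamma_B^\psi(\phi_K=a+j)$. For $i<j$, apply~\eqref{eq:holley} to the boundary conditions $\psi+1$ and $\psi$ and the events $\{\phi_K=a+i+1\}$ and $\{\phi_K=a+j\}$. This gives
\[
p_a(i)p_a(j)\le p_a(i+1)p_a(j-1).
\]
So $p_a$ is log-concave, and its support is an interval.

\begin{lemma}\label{lem:dichotomy}
Let $\rho$ be an extremal gradient Gibbs measure.
\begin{enumerate}
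\item If $\rho$ is smooth, then it is the gradient law of an extremal Gibbs measure $\kappa$. For $\rho$-almost every $\psi$, the measure $\kappa^\psi$ exists and is an integer translate of $\kappa$, and $\kappa^{\theta_z\psi}=\theta_z\kappa^\psi$ for $z\in\LL$.
\item If $\rho$ is rough, then $\|\gamma_{\Sigma_n}^{\psi+1}-\gamma_{\Sigma_n}^\psi\|_K\to0$ for $\rho$-almost every $\psi$ and every finite $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose a Gibbs measure with gradient law $\rho$ into extremal components. Since $\rho$ is extremal, almost every component $\kappa$ has gradient law $\rho$. For $\kappa$-almost every $\psi$ we have $\gamma_{\Sigma_n+z}^\psi\to\kappa$ for all $z$. This proves the first statement.

Now let $\rho$ be rough, and let $\psi$ be such that the gradient law of $\gamma_{\Sigma_n}^\psi$ tends to $\rho$. We claim that $\varepsilon_n:=\max_j\gamma_{\Sigma_n}^\psi(\phi(0)=j)$ tends to zero. Otherwise, along a subsequence, the log-concave law of $\phi(0)$ is tight after subtraction of its mode. A limit of the recentered measures is then a Gibbs measure with gradient law $\rho$, a contradiction.

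We may assume that $0\in K$. Since each $p_a$ is unimodal,
\[
\|\gamma_{\Sigma_n}^{\psi+1}-\gamma_{\Sigma_n}^\psi\|_K=\sum_{a:\,a(0)=0}\max_jp_a(j)\le\sum_{a:\,a(0)=0}\min\Big\{\varepsilon_n,\sum_jp_a(j)\Big\}.
\]
This tends to zero because the differences in $K$ are tight.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $\rho$ and $\rho'$ be extremal gradient Gibbs measures that interlace. If one of them is rough, then $\rho=\rho'$. If both are smooth, then for $\rho\times\rho'$-almost every $(\psi,\psi')$ there is an integer $k$ with
\begin{equation}\label{eq:sandwich}
\kappa^{\psi'}+k\preceq\kappa^\psi\preceq\kappa^{\psi'}+k+1.
\end{equation}
\end{lemma}

\begin{proof}
Take coupled samples $\eta'\le\eta\le\eta'+1$. Let $P'$, $P$ and $P''$ be the laws of $\phi_K$ under $\gamma_{\Sigma_n}$ with these three boundary conditions. Then $P'\preceq P\preceq P''$. In the smooth case, let $n\to\infty$ and use Lemma~\ref{lem:dichotomy}.

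Otherwise we may assume by symmetry that $\rho'$ is rough. For $a\le b$ in $\Z^K$, inequality~\eqref{eq:holley} gives $P(a)P'(b)\le P(b)P'(a)$. Let $I$ be the smallest increasing set containing $\{P>P'\}$. Then $P\ge P'$ on $I$ and $P\le P'$ outside $I$. Hence
\[
\|P-P'\|_K=P(I)-P'(I)\le P''(I)-P'(I)\le\|P''-P'\|_K.
\]
The right side tends to zero by Lemma~\ref{lem:dichotomy}. The gradient laws of $P$ and $P'$ tend to those of $\rho$ and $\rho'$, and so $\rho=\rho'$.
\end{proof}

\subsection{The height offset}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose first that for some phase $\mu$ of slope $u$, the component $\mu^\psi$ is rough with positive probability. Let $\mu'$ be any phase of slope $u$. By Theorem~\ref{thm:interlace} and Fubini's theorem, some rough $\mu^\psi$ interlaces with almost every component of $\mu$ and of $\mu'$. Lemma~\ref{lem:pair} gives $\mu=\mu^\psi=\mu'$. This is the first alternative.

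Otherwise almost every component of every phase of slope $u$ is smooth. Each phase $\mu$ is then smooth, being the gradient law of $\int\kappa^\psi\,d\mu(\psi)$. The means $M^\psi(x)$ are finite by log-concavity. Moreover~\eqref{eq:sandwich} holds almost surely for independent samples from any two phases. In particular,
\begin{equation}\label{eq:means}
M^\psi-M^{\psi'}\text{ takes its values in an interval $[k,k+1]$ with $k\in\Z$.}
\end{equation}

\emph{Existence of the offset.} Apply~\eqref{eq:means} with $\mu'=\mu$ at the vertices $x$ and $0$, and integrate over $\psi'$. This shows that $M^\psi(x)-M^\psi(0)$ is within one of $\mu(\phi(x)-\phi(0))=u(x)+O(1)$. Therefore the process
\[
x\mapsto M^\psi(x)-u(x)-\sup_y\big(M^\psi(y)-u(y)\big)
\]
is bounded. It depends only on the gradient of $\psi$, and it is stationary under $\LL$. By the ergodic theorem $\chi(\psi)$ exists. It satisfies
\[
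\chi(\psi+1)=\chi(\psi)+1,\qquad\chi(\theta_z\psi)=\chi(\psi)+u(z)\quad(z\in\LL).
\]
The law of $\chi$ modulo one is thus invariant under rotation by $u(\LL)$. If $u$ is irrational, it is uniform. If $u$ has denominator $q$, then $q\chi$ modulo one is invariant, hence constant, and the law is uniform on a coset of $q^{-1}\Z/\Z$. Also, \eqref{eq:sandwich} shows that $\chi(\psi)<\chi(\psi')$ implies $\kappa^\psi\preceq\kappa^{\psi'}$.

\emph{Close offsets give close measures.} Let $\psi\sim\mu$ and $\psi'\sim\mu'$ be independent. For $0\le\varepsilon<1/2$, let $\Omega_\varepsilon$ be the event that $\chi(\psi)-\chi(\psi')$ is within $\varepsilon$ of an integer. It is invariant under simultaneous shifts. Suppose that it has positive probability. On $\Omega_\varepsilon$, choose the additive constant of $\psi'$ so that $|\chi(\psi)-\chi(\psi')|\le\varepsilon$.

By~\eqref{eq:means}, the function $M^\psi-M^{\psi'}$ does not change sign. Given $\Omega_\varepsilon$, its absolute value is thus a bounded $\LL$-stationary process with spatial average at most $\varepsilon$. Its expectation at any vertex is at most $\iota\varepsilon$, where $\iota$ is the index of $\LL$. As $\kappa^\psi$ and $\kappa^{\psi'}$ are ordered, a monotone coupling gives
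\begin{equation}\label{eq:lip}
\EE\big[\|\kappa^\psi-\kappa^{\psi'}\|_K\,\big|\,\Omega_\varepsilon\big]\le\sum_{x\in K}\EE\big[|M^\psi(x)-M^{\psi'}(x)|\,\big|\,\Omega_\varepsilon\big]\le\iota|K|\varepsilon.
\end{equation}
Given $\Omega_\varepsilon$, the gradient law of $\psi$ is invariant and absolutely continuous with respect to $\mu$. By ergodicity it equals $\mu$, and likewise for $\psi'$. So by~\eqref{eq:lip}, the laws of the differences in $K$ under $\mu$ and $\mu'$ are at distance at most $\iota|K|\varepsilon$.

\emph{Conclusion.} If $u$ is irrational, then $\Omega_\varepsilon$ has positive probability for every $\varepsilon>0$, and so $\mu=\mu'$. If $u$ is rational and the two cosets agree, then $\Omega_0$ has positive probability, and again $\mu=\mu'$. Finally, \eqref{eq:lip} with $\varepsilon=0$ shows that almost surely $\chi(\psi)=\chi(\psi')$ implies $\kappa^\psi=\kappa^{\psi'}$. This completes the ordering statement. It also shows that for rational $u$ the value of $\chi(\psi)$ modulo one determines $\mu^\psi$. The converse holds by Lemma~\ref{lem:dichotomy}, so there are exactly $q$ components.
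\end{proof}

\section{Applications}

\subsection{Simply attractive potentials}

Sheffield proved that the minimal phase of an allowable slope is unique if $E=\R$, if $d=2$, or if the slope is irrational~\cite[Chapters~8 and~9]{S}. Theorem~\ref{thm:minimal} gives the following strengthening.

\begin{corollary}
Let $\Phi$ be simply attractive and let $u$ be allowable. If $E=\R$, if $d=2$, or if $u$ is irrational, then there is exactly one ergodic gradient Gibbs measure of slope $u$ with finite specific free energy.
\end{corollary}

Adhikari, Gheissari and Peled~\cite[Theorem~1.1]{AGP} prove uniqueness of the minimal phase for $E=\Z$ and $\LL=\Z^d$, when there are two coordinates in which the slope vanishes and the interaction is even and sufficiently strong. By Theorem~\ref{thm:minimal}, their measure too is unique among all ergodic gradient Gibbs measures of that slope and of finite specific free energy. This covers their infinite families of non-crossing surfaces, for which the potential is neither isotropic nor Lipschitz.

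\subsection{Many-body potentials}

Theorems~\ref{thm:interlace} and~\ref{thm:class} apply to any simply attractive potential with $E=\Z$, plus any periodic finite-range family of terms of the following two kinds. There is no restriction on their strength.

The first kind is $\Phi_A(\phi)=f(\osc_A\phi)$, where $f\ge0$ is convex and nondecreasing. The oscillations of $\phi\vee\psi$ and $\phi\wedge\psi$ have a sum and a maximum no larger than those of $\phi$ and $\psi$, which gives submodularity.

The second kind is $\Phi_A(\phi)=\sum_{j\in\Z}f(A\cap\{\phi\ge j\})$, where $f\ge0$ is a submodular function on the subsets of $A$ with $f(\emptyset)=f(A)=0$. Thus the level sets of the surface may be given an arbitrary local submodular boundary energy.

\end{document}
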